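\documentclass{amsart}

\usepackage{amssymb}
\usepackage[all]{xy}

\newcommand{\C}{\mathbb{C}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\OO}{\mathcal{O}}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\ext}{ext}
\DeclareMathOperator{\coker}{coker}
\DeclareMathOperator{\MI}{MI}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}

\begin{document}

\title{Singular instanton moduli and very free curves}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
In \cite{Faenzi} D. Faenzi suggested that the moduli spaces of rank two instanton bundles on a general Fano threefold of Picard number one are smooth and irreducible. We prove that on every Fano threefold of Picard number one they are singular for all sufficiently large charges. More generally, we construct singular points of instanton moduli spaces, with arbitrarily large obstruction spaces, on every smooth projective rationally connected threefold. The main tool is an injectivity theorem for the restriction of cohomology classes to very free rational curves.
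\end{abstract}

\maketitle

\section{Introduction.}

In \cite{Faenzi} and \cite{Kuznetsov} D. Faenzi and A. Kuznetsov extended the notion of an instanton bundle \cite{ADHM} from $\PP^3$ to other Fano threefolds. Faenzi proposed as a natural conjecture that the resulting moduli spaces are smooth and irreducible when the threefold is general in its deformation class. The smoothness question is raised again in \cite{ComaschiFaenzi} and, for threefolds of higher Picard number, in \cite{CasnatiGenc}.

Let $X$ be a smooth complex projective rationally connected threefold, for example a Fano threefold, and let $H$ be an ample divisor. By an {\em instanton} on $X$ we mean a rank two vector bundle $F$, slope stable with respect to $H$, such that
\[
\det F \simeq \omega_X \qquad \text{and} \qquad H^i(X,F)=0 \quad \text{for all } i .
\]
The instantons form an open subscheme of the moduli scheme of stable sheaves. Its tangent space at $F$ is $\Ext^1(F,F)$ and the obstructions lie in $\Ext^2(F,F)$, see \cite[\S 4.5]{HL}. We write $\ext^i$ for $\dim \Ext^i$.

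Suppose that $X$ is Fano and $H$ generates its Picard group, and write $K_X=-i_XH$. Then $F$ has a unique twist $E$ with $c_1(E) \in \{0,-H\}$, and $k=H\cdot c_2(E)$ is called the {\em charge}. The instantons of charge $k$ form Faenzi's moduli scheme $\MI_X(k)$. For $X=\PP^3$ the bundles $E=F(2)$ are the classical mathematical instantons. The expected dimension $\delta = 1-\chi(F,F)$ of $\MI_X(k)$ equals
\[
8k-3, \qquad 6k-6, \qquad 4k-3, \qquad 2k-g_X-2
\]
for $i_X=4,3,2,1$ respectively, where $g_X$ is the genus. Faenzi constructed a generically smooth component of this dimension, under mild assumptions on $X$ when $i_X=1$.

The whole space is known to be smooth in a number of cases of small charge, listed in the introduction of \cite{Faenzi}. The singular examples recorded there, due to M. C. Brambilla and Faenzi, also have small charge and live on special threefolds of genus $5$ and $7$. This is the reason for the generality assumption in the conjecture. Faenzi also reports an argument outlined by A. Langer which suggests that smoothness and irreducibility cannot both hold in all charges on the quadric. Our main result is that smoothness fails on every member of every deformation class.

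\begin{theorem} \label{fano}
Let $X$ be a smooth Fano threefold of Picard number one and let $r \geq 1$. For all sufficiently large $k$ the scheme $\MI_X(k)$ has a singular point at which the tangent space has dimension at least $\delta+r$.
\end{theorem}

The proof uses no monads, no automorphisms and no rational parametrization of $X$. The Fano hypothesis serves only to reach every large charge.

\begin{theorem} \label{main}
Let $X$ be a smooth projective rationally connected threefold, let $H$ be an ample divisor and let $r \geq 1$. There are instantons $F$ on $X$, with $H \cdot c_2(F)$ arbitrarily large, such that
\begin{enumerate}
\item $\ext^2(F,F) \geq r$, and
\item $F$ is a singular point of the moduli scheme of stable sheaves.
\end{enumerate}
\end{theorem}

We obtain no explicit bound on the charge, and we do not address irreducibility, which for $\PP^3$ is the subject of \cite{Tikhomirov}.

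The case $X=\PP^3$ needs a comment. There, smoothness holds for $k \leq 5$ by \cite{KO,CTT}, and M. Hauzer and Langer \cite{HauzerLanger} found counterexamples to related conjectures on framed instanton sheaves. M. Jardim and M. Verbitsky \cite{JV} state that framed instanton bundles of rank $s$ and charge $c$ form a smooth space of dimension $4sc$, and deduce that every $\MI_{\PP^3}(k)$ is smooth. Theorem~\ref{fano} contradicts this. In rank four one can see directly that their statement cannot hold. Let $E_1$ and $E_2$ be the 't Hooft bundles \cite{Hartshorne} of charge $n \geq 3$ given by $n+1$ lines from the first and from the second ruling of a smooth quadric $\Sigma$. They have quotients $\OO_\Sigma(-n,1)$ and $\OO_\Sigma(1,-n)$. Since $H^3(E_1 \otimes E_2(-2))=0$, there are surjections
\[
H^2(E_1 \otimes E_2) \longrightarrow H^2(E_1 \otimes E_2|_\Sigma) \longrightarrow H^2(\OO_\Sigma(1-n,1-n)) \neq 0 .
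\]
Thus the tangent space at a framing of $E = E_1 \oplus E_2$, which has dimension $4sc+\ext^2(E,E)$, is too large. Nothing below depends on \cite{JV} or on this example.

To prove the theorems we place the obstruction on a curve $Y \subset X$. We then find a blow-up of $X$ with a line bundle which has no cohomology and whose direct image vanishes along $Y$. The 't Hooft construction on this blow-up gives bundles which descend to obstructed instantons on $X$. Finally, a degeneration to non-locally free sheaves produces singular points. The sections depend on each other as follows.
\[
\xymatrix@C=1.6pc{
& & \txt{\S 2 \\ rational curves} \ar@{=>}[dl] \ar@{=>}[d] \ar@{=>}[dr] & \\
\txt{\S 3 \\ the curve $Y$} \ar@{=>}[r] & \txt{\S 4 \\ the blow-up} \ar@{=>}[r] & \txt{\S 5 \\ obstructions} \ar@{=>}[r] & \txt{\S 6 \\ singularities}
}
\]
We work over $\C$ and use the same symbol for a divisor and its line bundle.

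\section{Very free curves}

In this section $W$ is a smooth projective rationally connected threefold. A morphism $f : \PP^1 \to W$ is {\em free} if $f^*T_W$ is globally generated and {\em very free} if $f^*T_W$ is ample. These morphisms form smooth open subschemes of $\Hom(\PP^1,W)$. By a {\em family} on $W$ we mean a connected component $V$ of the very free locus. We write $D \cdot V$ for the degree of a divisor $D$ on its members.

We use the following standard facts, see \cite[II.3, II.7, IV.3]{Kollar} and, for the last one, also \cite[\S 2]{GHS}.
\begin{itemize}
\item[(a)] The evaluation maps of $V$ at one point and at two distinct points of $\PP^1$ are smooth. A general member is an embedding, avoids any given subset of codimension two and is transversal to any given reduced divisor.
\item[(b)] There is a very free curve through every point $p$. Its general deformation through $p$ has a general tangent direction at $p$, and meets a given subset of codimension two at most in $p$.
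\item[(c)] Let $V$ be a family and $V'$ a component of the free locus. Smoothing nodal unions $R \cup R'$ of their members gives a family, which we denote by $V+V'$. Its closure in the space of stable maps contains such unions with $R$ general in $V$ and with $R'$ general in $V'$.
\item[(d)] A rational curve can be smoothed to a very free curve after attaching enough very free curves. Hence its numerical class is the difference of the classes of two families.
\end{itemize}
The family in (c) may depend on choices, and any choice will do. We also need the following result from \cite{Kollar2}.

\begin{theorem}[J. Koll\'ar] \label{kollar}
There is a dominant morphism $B \times \PP^1 \to W$, with $B$ irreducible, having the following property. For every \'etale morphism $W' \to W$ from an irreducible variety, the curve $W' \times_W (\{b\} \times \PP^1)$ is irreducible for general $b \in B$.
\end{theorem}

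Call a family $V$ {\em full} if
\begin{itemize}
\item $D \cdot V>0$ for every prime divisor $D \subset W$, and
\item for every finite surjection $\nu : W' \to W$ of degree $>1$, with $W'$ normal and irreducible, a general member of $V$ does not factor through $\nu$.
\end{itemize}

\begin{proposition} \label{full}
Full families exist, and the sum of a full family and any family is full. Let $L$ be a divisor which has positive degree on some family, negative degree on another, and degree one on some rational curve. Then every integer is of the form $L \cdot V$ with $V$ full.
\end{proposition}

\begin{proof}
If a stable map is a limit of morphisms $\PP^1 \to W$ which factor through a finite map $\nu$, then it factors through $\nu$. Indeed, the total space of a one-parameter degeneration is normal, so a lift on the generic fibre extends. By (c), the second condition of fullness therefore passes from either summand to $V+V'$. So does the first, because free curves have nonnegative degree on effective divisors.

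A general curve in theorem~\ref{kollar} is free. Let $V'$ be the component of the free locus containing it. Applying the theorem to the \'etale locus of $\nu$, we see that some member of $V'$, and hence a general one, does not factor through $\nu$. Thus $V_0=V+V'$ satisfies the second condition for any family $V$.

Suppose that a prime divisor $D$ has degree zero on a family. Then no member meets $D$. For if one did, at a point $p$, all its deformations through $p$ would lie in $D$, whereas they sweep out a dense subset of $W$. The members of $V_0$ cover a dense open set, so only finitely many prime divisors have degree zero on $V_0$. For each of them, add to $V_0$ a family having a member through one of its points. The result is full.

The degrees of $L$ on families form a subsemigroup of $\Z$ with elements of both signs, hence a subgroup. By (d) it contains $1$. Adding a fixed full family proves the last assertion.
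\end{proof}

The next result is an algebraic analogue of the injectivity of the Penrose transform \cite{EPW}. As in twistor theory, one differentiates along the fibres of the evaluation map.

\begin{theorem} \label{penrose}
Let $V$ be a full family and let $\mathcal{G}$ be a vector bundle on $W$ whose restriction to a general member has all summands of degree $\leq -2$. Let $\Omega \subset W$ be open with complement of codimension at least two. Then a nonzero class $\alpha \in H^1(\Omega,\mathcal{G})$ has nonzero restriction to a general member of $V$.
\end{theorem}

\begin{proof}
Replace $V$ by a dense open subset, so that all members lie in $\Omega$ and satisfy the degree bound. Let $e : \PP^1 \times V \to \Omega$ be the evaluation and $q : \PP^1 \times V \to V$ the projection. Then $q_*e^*\mathcal{G}=0$ and $R^1q_*e^*\mathcal{G}$ is a vector bundle, of which $f \mapsto f^*\alpha$ is a section. Assume that this section is zero. By the Leray sequence $e^*\alpha=0$. Hence $e$ lifts to a morphism $s : \PP^1 \times V \to P$, where $P \to \Omega$ is the $\mathcal{G}$-torsor of class $\alpha$.

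The differential of $s$ maps the bundle $\mathcal{K}=\ker (de)$ to $e^*\mathcal{G}$. The restriction of $\mathcal{K}$ to $\PP^1 \times \{f\}$ is an extension of $T_{\PP^1}$ by the kernel of
\[
H^0(f^*T_W) \otimes \OO_{\PP^1} \longrightarrow f^*T_W ,
\]
and this kernel is a sum of copies of $\OO(-1)$. So this restriction has no nonzero map to $f^*\mathcal{G}$. It follows that $ds$ kills $\mathcal{K}$, and the closure of the image of $s$ is an irreducible threefold dominating $\Omega$.

Let $W'$ be the normalization of $W$ in the function field of this threefold. Since $\PP^1 \times V$ is normal, $e$ factors through $W'$, and fullness gives $W'=W$. Thus $s=\sigma \circ e$ for a rational section $\sigma$ of $P$. The map $e$ is smooth and its image meets every prime divisor of $\Omega$. Since $s$ is regular, $\sigma$ has no polar divisor. It is therefore regular, and $\alpha=0$.
\end{proof}

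\section{Symmetric matrices}

We will construct a curve $Y \subset X$ and a divisor $A$ such that $A$ is nonspecial on $Y$, while $2A-K_X$ is special on the first infinitesimal neighbourhood of $Y$. The construction uses the quadratic form on the cokernel of a symmetric matrix, familiar from the theory of even sets of nodes \cite{CC}, and the following vanishing theorem from \cite{AG}.

\begin{theorem}[A. Andreotti, H. Grauert] \label{ag}
Let $m$ be a hermitian line bundle on a smooth projective variety of dimension $d$, whose curvature has at least $d-q$ positive eigenvalues at every point. For every vector bundle $\mathcal{G}$ we have $H^i(\mathcal{G} \otimes m^{\otimes n})=0$ for $i>q$ and $n \gg 0$.
\end{theorem}

We also use the following observation twice.
\begin{itemize}
\item[$(*)$] Let $\psi : \mathcal{A} \to \mathcal{B}$ be a map of coherent sheaves on a smooth projective threefold, with $\mathcal{A}$ torsion free, and let $\mathcal{K}$ be a vector bundle with $H^3(\mathcal{K})=0$. If, away from a curve, $\psi$ is onto and has kernel $\mathcal{K}$, then $H^2(\psi)$ is onto.
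\end{itemize}
Indeed, $\ker \psi$ embeds in its double dual $\mathcal{K}$ with quotient of dimension $\leq 1$. Hence $H^3(\ker \psi)=0$, and also $H^2(\coker \psi)=0$.

Let $\mathbb{A}$ be the space of pairs $(\phi,\sigma)$, where $\phi$ is a symmetric $5 \times 5$ matrix with zero diagonal and $\sigma$ is a row of length $5$. Let $\Delta \subset \mathbb{A}$ be the subscheme defined by the maximal minors of the $6 \times 5$ matrix formed by $\phi$ and $\sigma$.

\begin{proposition} \label{matrices}
Outside a closed subset of codimension $\geq 4$ in $\mathbb{A}$, the scheme $\Delta$ is smooth of codimension two. A general $\phi$ is invertible, and those of corank $\geq 2$ form a subset of codimension $\geq 2$.
\end{proposition}

\begin{proof}
The matrix with all off-diagonal entries equal to $1$ is invertible. Call $0 \neq v \in \C^5$ {\em thin} if it has at most two nonzero coordinates. For thin $v$ the equation $\phi v=0$ imposes four conditions, and $\sigma v=0$ imposes one more. The thin vectors form a curve in $\PP^4$. So the pairs killing a thin vector have codimension $\geq 4$, and the matrices $\phi$ killing one have codimension $\geq 3$.

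If $v$ is not thin, then $\phi \mapsto \phi v$ maps onto $\C^5$, because the equations $v_iw_j+v_jw_i=0$ for $i \neq j$ force $w=0$. At a pair whose common kernel is $\C v$, the space $\mathbb{A}$ is therefore transversal to the variety of $6 \times 5$ matrices of rank four. So $\Delta$ is smooth of codimension two there.

It remains to consider a plane in $\C^5$ without thin vectors. After renumbering it has a basis $v=(1,0,v_3,v_4,v_5)$, $v'=(0,1,v_3',v_4',v_5')$. Suppose that $\phi v=\phi v'=0$. The last three rows of both equations and the second row of the first express all entries of $\phi$ in terms of $\phi_{34},\phi_{35},\phi_{45}$. The first row of $\phi v=0$ then reads $\sum_{i,j \geq 3} \phi_{ij}v_iv_j=0$, which is a nontrivial condition as $v$ is not thin. Thus killing the plane imposes at least eight conditions on $\phi$, and two on $\sigma$. Planes depend on six parameters, which gives both estimates.
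\end{proof}

\begin{theorem} \label{curve}
Let $X$ be a smooth projective threefold and let $r \geq 1$. There are an ample divisor $A$, with $2A-K_X$ ample and $H^i(X,A)=0$ for $i>0$, and a nonempty smooth curve $Y \subset X$, possibly disconnected, such that
\[
H^1(Y,\OO_Y(A))=0 \qquad \text{and} \qquad \dim H^2(X,I_Y^2(2A-K_X)) \geq r .
\]
\end{theorem}

\begin{proof}
We first construct $Y$ on a finite cover of $X$. Let $J$ be the third power of an elliptic curve. Choose finite maps from $X$ and $J$ to $\PP^3$ and compose one of them with a general projectivity. By Kleiman's transversality theorem the fibre product is smooth. A connected component $T$ is a threefold with finite surjections $f : T \to X$ and $g : T \to J$.

Take pairwise nonproportional vectors $w_1,\dots,w_5 \in \Q^3$ and a small rational number $\epsilon>0$, and put
\[
q_i(x)=|x|^2-(1+\epsilon)\frac{\langle x,w_i \rangle^2}{|w_i|^2} .
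\]
Each $q_i$ has signature $(2,1)$, and $q_i+q_j$ is positive definite for $i \neq j$. After multiplication by a common positive integer, these forms give line bundles $m_i$ on $J$ with constant curvature of signature $(2,1)$, such that $m_i+m_j$ is ample for $i \neq j$.

Fix a divisor $Q$ on $T$ with $h^0(Q) \geq r$, and set
\[
\Lambda=K_T+f^*K_X-Q, \qquad M_i=n\,g^*m_i, \qquad M=\bigoplus_{i=1}^5 \OO(M_i), \qquad S=2\sum_{i=1}^5 M_i-5\Lambda .
\]
For $n$ large, $M_i+M_j-\Lambda$ is very ample whenever $i \neq j$, and
\begin{equation} \label{vanishing}
H^0(Q-S)=0, \qquad H^2(M)=0, \qquad H^3(M^\vee(\Lambda))=0 .
\end{equation}
The last two equalities follow from theorem~\ref{ag}, applied on $J$ to $g_*\OO_T$ and $g_*\OO(\Lambda)$. Fix such an $n$. Let $A$ be a large multiple of an ample divisor on $X$, and put $P=f^*A-S$ and $D=2A-K_X$. We may assume that $D$ is ample, that each $P+M_i-\Lambda$ is very ample, and that $A$, $D$, $f^*A$, $f^*D$, $P$ and $f^*D-S$ have no higher cohomology.

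Choose general sections
\[
\phi_{ij}=\phi_{ji} \in H^0(M_i+M_j-\Lambda) \quad (i \neq j), \qquad \sigma_i \in H^0(P+M_i-\Lambda),
\]
and put $\phi_{ii}=0$. Let $Y \subset T$ be the degeneracy scheme of $(\phi,\sigma) : M^\vee(\Lambda) \to M \oplus \OO(P)$. By proposition~\ref{matrices} and Bertini's theorem, $Y$ is a smooth curve or empty, and it meets the ramification divisor of $f$ in a finite set. Moreover $\det \phi$ defines a divisor in the class $S$, which we again call $S$, and $\phi$ has corank one on $S$ away from a curve.

We claim that $f$ embeds $Y$. Let $z \subset T$ be a subscheme of length two. All our sections belong to very ample systems, so they can be prescribed on $z$. By proposition~\ref{matrices} the condition $z \subset Y$ has codimension $\geq 4$, both when $z$ is a pair of points and when it is a tangent vector. On the other hand, the subschemes $z$ lying in a fibre of $f$ form a set of dimension $\leq 3$. For pairs this holds because $f$ is finite. For tangent vectors it holds because $df$ is invertible off a surface and vanishes at only finitely many points. So $Y$ contains no such $z$, which proves the claim.

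Write $I$ for the ideal of $Y$ in $T$. The Hilbert--Burch resolution is
\[
0 \longrightarrow M^\vee(\Lambda) \longrightarrow M \oplus \OO(P) \longrightarrow I(f^*A) \longrightarrow 0 .
\]
By (\ref{vanishing}) we get $H^2(I(f^*A))=0$, and so $H^1(\OO_Y(A))=0$.

The resolution also shows that $\coker \phi$ is a quotient of $I(f^*A)$. The adjugate of $\phi$ is a symmetric form on $M$ with values in $\OO(S+\Lambda)$. Modulo $\det \phi$ it descends to $\coker \phi$, and it is surjective where $\phi$ has corank one. As $Y$ is smooth, the symmetric square of $I$ is $I^2$. After twisting by $-f^*K_X$ we obtain a map
\[
I^2(f^*D) \longrightarrow \OO_S(S+K_T-Q)=\omega_S(-Q)
\]
which away from a curve is onto with kernel $\OO(f^*D-S)$. By $(*)$, Serre duality on $S$ and (\ref{vanishing}),
\[
h^1((\OO_T/I^2)(f^*D))=h^2(I^2(f^*D)) \geq h^0(\OO_S(Q)) \geq r .
\]
In particular $Y$ is nonempty. Identify it with its image in $X$. The natural map $\OO_X/I_Y^2 \to f_*(\OO_T/I^2)$ is an isomorphism at the generic points of $Y$, since $f$ is \'etale there. After twisting by $D$ it is therefore onto on $H^1$. Hence $h^2(I_Y^2(D))=h^1((\OO_X/I_Y^2)(D)) \geq r$.
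\end{proof}

\section{Acyclic line bundles}

From now on $X$, $H$ and $r$ are as in theorem~\ref{main}, and we fix $A$ and $Y$ as in theorem~\ref{curve}. The sheaf $I_Y(A)$ has no cohomology in degrees two and three. We remove its remaining cohomology by blowing up further curves.

\begin{theorem} \label{blowup}
There are a composition $\pi : W \to X$ of blow-ups along smooth curves and a divisor $L$ on $W$ with the following properties.
\begin{enumerate}
\item The divisor $\pi^*A-L$ is effective and exceptional, and $\pi_*\OO(L) \subset I_Y(A)$.
\item $H^i(W,L)=0$ for all $i$.
\item Every integer is the degree of $L$ on a full family.
\item Every scheme-theoretic fibre $\Phi$ of positive dimension is of one of two types, where $\rho \geq 1$ depends on the fibre.
\begin{itemize}
\item $\Phi \simeq \PP^1$, with $K_W \cdot \Phi=-1$ and $L \cdot \Phi=\rho$.
\item $\Phi=\Phi' \cup \Phi''$ consists of two copies of $\PP^1$ meeting in a node, on which $K_W$ has degrees $(0,-1)$ and $L$ has degrees $(\rho-1,1)$.
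\end{itemize}
Only finitely many fibres are of the second type. The fibre over a general point of $Y$ is of the first type, with $\rho=1$.
\end{enumerate}
\end{theorem}

\begin{proof}
Choose a smooth very free curve $R_0 \subset X \setminus Y$ with normal bundle $\OO(c) \oplus \OO(d)$, where $2 \leq c \leq d$. A general deformation of a double cover of any very free curve will do. Take distinct points $p_1,\dots,p_d \in R_0$, and successively let $B_i$ be a general deformation of $R_0$ through $p_i$. By (b), the curves $Y,B_1,\dots,B_d$ are disjoint, and $B_i$ meets $R_0$ only in $p_i$, with a general tangent direction. Let $W_1$ be the blow-up of these disjoint curves, with exceptional divisors $E_Y,E_1,\dots,E_d$, and put
\[
\rho_0=\lfloor A \cdot R_0/d \rfloor+1, \qquad L_1=A-E_Y-\rho_0(E_1+\dots+E_d).
\]

Blowing up $B_i$ changes the normal bundle of $R_0$ by a general elementary modification at $p_i$, which lowers the larger of its two degrees by one. After $d$ such steps the total degree is $c \geq 2$ and both degrees are still positive. So the strict transform of $R_0$ is very free, and $L_1$ has degree $A \cdot R_0-d\rho_0<0$ on it. In particular $H^0(L_1)=0$. A very free curve of $X$ avoiding the centres gives a family on which $L_1$ is positive.

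By semicontinuity the summands of $N_{B_i}$ have degree $\leq d$. Hence the summands of $S^jN_{B_i}^\vee(A)$ have nonnegative degree for $j<\rho_0$, and $H^1((\OO_X/I_{B_i}^{\rho_0})(A))=0$. The cohomology of $L_1$ is that of $I_Y\prod_i I_{B_i}^{\rho_0}(A)$. Theorem~\ref{curve} now gives $H^2(L_1)=H^3(L_1)=0$.

Suppose inductively that $(W_j,L_j)$ satisfies (1) and (4), that $L_j$ takes both signs on families, and that $H^i(L_j)=0$ for $i \neq 1$. Then (3) holds by proposition~\ref{full}. If $H^1(L_j) \neq 0$, let $C$ be a general member of a full family on which $L_j$ has degree $-2$. By theorem~\ref{penrose} the restriction
\[
H^1(W_j,L_j) \longrightarrow H^1(C,L_j) \simeq \C
\]
is onto. Let $W_{j+1}$ be the blow-up of $C$ and put $L_{j+1}=L_j-E_C$. Its cohomology is that of $I_C(L_j)$. So $h^1$ drops by one and the other groups remain zero. General members of families avoid $C$, so both signs still occur. Property (1) is clear.

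We check (4). By (a), the curve $C$ avoids the reducible fibres and is transversal to the exceptional divisor of $W_j \to X$. Pairs of distinct points lying in a common fibre have codimension three in $W_j \times W_j$, so $C$ meets no fibre twice. In particular $C$ embeds in $X$. Over the points of $C$ outside the exceptional divisor we get fibres of the first type with $\rho=1$. If $C$ meets a fibre $\Phi$, choose local coordinates in which $\Phi$ and $C$ have ideals $(x,t)$ and $(y,t)$. In the chart $t=ys$ of the blow-up the inverse image of $\Phi$ has ideal $(x,ys)$, and in the other chart it is smooth. It is therefore a nodal curve, with the degrees required for the second type. The process stops after $h^1(L_1)$ steps.
\end{proof}

\section{Obstructed instantons}

Fix $\pi : W \to X$ and $L$ as in theorem~\ref{blowup} and write $K=K_W$. By a {\em fibre} we now mean a fibre of $\pi$ of positive dimension. A {\em configuration} is a disjoint union $Z \subset W$ of smooth very free curves of $L$-degree $-1$ which avoids the reducible fibres and is embedded in $X$ by $\pi$. As in the last proof, a configuration can be enlarged by a general member of any family of $L$-degree $-1$, and the new curve can be chosen to avoid finitely many given fibres.

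For a configuration $Z$ put $U_Z=\Ext^1(I_Z(L),\OO(K-L))$. This vector space parametrizes a flat family of extensions
\begin{equation} \label{serre}
0 \longrightarrow \OO(K-L) \longrightarrow G_{Z,u} \longrightarrow I_Z(L) \longrightarrow 0, \qquad u \in U_Z .
\end{equation}
The sheaves $\OO(L)$, $\OO(K-L)$ and $\OO_Z(L)$ have no cohomology, so neither has $G_{Z,u}$.

Along a component $R$ of $Z$, the local extension class of $u$ is an element of $H^0(\omega_R(-2L)) \simeq \C$, which we call the {\em weight} of $u$ at $R$. By the Serre correspondence \cite{Hartshorne}, $G_{Z,u}$ is locally free when all weights are nonzero. For a subconfiguration $Z' \subset Z$, pullback of extensions gives an inclusion $U_{Z'} \subset U_Z$, and
\begin{equation} \label{kernel}
G_{Z,u}=\ker\bigl(G_{Z',u} \longrightarrow \OO_{Z \setminus Z'}(L)\bigr) \qquad \text{for } u \in U_{Z'} .
\end{equation}

Call $u$ {\em regular} if $R^1\pi_*G_{Z,u}=0$. As the fibres of $\pi$ have dimension $\leq 1$, the theorem on formal functions shows that this is equivalent to $H^1(G_{Z,u}|_\Phi)=0$ for all fibres $\Phi$. By cohomology and base change the regular $u$ form an open subset of $U_Z$, over which the sheaves
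\[
F_{Z,u}=\pi_*G_{Z,u}
\]
form a flat family on $X$.

\begin{proposition} \label{config}
There is a configuration $Z_0$ such that every configuration $Z \supset Z_0$ has the following properties.
\begin{enumerate}
\item A general $u \in U_Z$ has all weights nonzero.
\item For every fibre $\Phi$ there is a subconfiguration $Z' \subset Z$, disjoint from $\Phi$, for which the restriction $U_{Z'} \to H^1(\Phi,K-2L)$ is onto.
\item No effective divisor $D$ on $X$ with $D \cdot H^2 \leq \max\{2A \cdot H^2,(A-\frac12K_X) \cdot H^2\}$ contains $\pi(Z)$.
\end{enumerate}
\end{proposition}

\begin{proof}
Let $\Phi$ be a fibre or the empty set. Say that a configuration $Z$ {\em detects} $\Phi$ if it is disjoint from $\Phi$ and $\Ext^2(I_Z(2L),I_\Phi(K))=0$. For disjoint $Z$ and $\Phi$ the dual of this group is
\[
\Ext^1(I_\Phi,I_Z(2L))=\ker\bigl(\Ext^1(I_\Phi,\OO(2L)) \longrightarrow H^1(Z,2L)\bigr).
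\]
The finite dimensional space $\Ext^1(I_\Phi,\OO(2L))$ embeds in $H^1(W \setminus \Phi,2L)$, because a retraction onto a line bundle extends across codimension two. Apply theorem~\ref{penrose} repeatedly to $\OO(2L)$ and a full family of $L$-degree $-1$. We find that enough general members of this family detect any finite list of such $\Phi$.

If $Z$ detects a fibre $\Phi$, then $U_Z=\Ext^1(I_Z(2L),\OO(K))$ maps onto
\[
\Ext^1(I_Z(2L),\OO_\Phi(K))=H^1(\Phi,K-2L).
\]
If $Z$ detects the empty set and $Z \sqcup R$ is a configuration, then the weight map $U_{Z \sqcup R} \to \Ext^2(\OO_R(2L),\OO(K)) \simeq \C$ is onto.

Choose $Z_1$ detecting the empty set and one general fibre of each exceptional prime divisor. Surjectivity is an open condition, so all but finitely many fibres satisfy (2) with $Z'=Z_1$. Choose $Z_2$ detecting the empty set and the remaining fibres, with $Z_1 \sqcup Z_2$ a configuration. Then (2) holds for every $Z \supset Z_1 \sqcup Z_2$. So does (1), since each component of $Z$ lies outside $Z_1$ or outside $Z_2$.

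Finally, the divisors of bounded degree in (3) are parametrized by a scheme of finite type. Containing a given curve is a closed condition, and no given divisor contains a general member of a family. By noetherian induction we obtain (3) after adding finitely many further curves.
\end{proof}

\begin{proposition} \label{regular}
If $Z \supset Z_0$, then a general $u \in U_Z$ is regular.
\end{proposition}

\begin{proof}
Let $\Phi$ be a fibre disjoint from $Z$. By duality on $\Phi$, the restriction of $u$ is a linear form $u_\Phi$ on $H^0(\omega_\Phi(2L-K))$. Every linear form occurs, by proposition~\ref{config}(2). Restrict (\ref{serre}) to $\Phi$ and dualize the connecting map. As $H^1(\OO_\Phi(L))=0$, this gives
\begin{equation} \label{hankel}
H^1(G_{Z,u}|_\Phi)^\vee=\{\,t \in H^0(\omega_\Phi(L-K)) \mid u_\Phi(ts)=0 \text{ for all } s \in H^0(\OO_\Phi(L))\,\}.
\end{equation}

Suppose that $\Phi$ is irreducible. Then $t$ and $s$ are binary forms of degrees $\rho-1$ and $\rho$. A given $t \neq 0$ imposes $\rho+1$ conditions on $u_\Phi$, and up to scalars $t$ depends on $\rho-1$ parameters. So (\ref{hankel}) vanishes for all $u$ outside a subset of codimension two. The fibres move in one-parameter families, so for general $u$ it vanishes on all irreducible fibres disjoint from $Z$.

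Finitely many fibres remain. For each of them the vanishing of $H^1(G_{Z,u}|_\Phi)$ is an open condition on $u$, and it suffices to find one $u$ satisfying it.

Let $\Phi=\Phi' \cup \Phi''$ be reducible. Take for $u_\Phi$ the sum of the evaluations at $\rho$ distinct smooth points, of which $\rho-1$ lie on $\Phi'$ and one on $\Phi''$. Sections of $\OO_\Phi(L)$ take arbitrary values at these points, so any $t$ in (\ref{hankel}) vanishes at all of them. Now $\omega_\Phi(L-K)$ has degrees $(\rho-2,1)$. Hence $t$ vanishes on $\Phi'$. It then has two zeros on $\Phi''$, so $t=0$.

Let $\Phi$ meet $Z$. Then $\Phi$ is irreducible and meets $Z$ in a single reduced point $p$. Take $u \in U_{Z'}$, with $Z'$ as in proposition~\ref{config}(2). By (\ref{kernel}), the quotient of $G_{Z,u}|_\Phi$ by its torsion is the inverse image of $\OO_\Phi(L)(-p)$ in $G_{Z',u}|_\Phi$. So (\ref{hankel}) holds with $s$ running over the sections which vanish at $p$. Take for $u_\Phi$ the sum of the evaluations at $\rho$ distinct points other than $p$. Again $t$ must vanish at these points, and as it has degree $\rho-1$ it is zero.
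\end{proof}

Call $(Z,u)$ {\em admissible} if $Z \supset Z_0$ and $u$ is regular with all weights nonzero. We have shown that for every $Z \supset Z_0$ this holds for a dense open set of $u \in U_Z$.

\begin{theorem} \label{obstructed}
Let $(Z,u)$ be admissible. Then $F=F_{Z,u}$ is an instanton with $\ext^2(F,F) \geq r$ and $\Ext^3(F,F)=0$. If $R$ is a general member of a family of $L$-degree $-1$, then $H^0(\pi^*F|_R)=0$ and the natural map $\pi^*F \to \OO_R(L)$ is onto.
\end{theorem}

\begin{proof}
Write $G=G_{Z,u}$. This is a rank two bundle with determinant $\omega_W$, so $G^\vee \otimes \omega_W \simeq G$. By Grothendieck duality
\[
R\mathcal{H}om(F,\omega_X) \simeq R\pi_*(G^\vee \otimes \omega_W) \simeq F .
\]
Thus $\mathcal{E}xt^i(F,\omega_X)=0$ for $i>0$, and $F$ is locally free. It has no cohomology because $G$ has none. Its determinant is $\omega_X$ because $\pi$ is an isomorphism over the complement of a curve. From (\ref{serre}) and theorem~\ref{blowup}(1) we get an exact sequence
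\begin{equation} \label{down}
0 \longrightarrow \OO(K_X-A) \longrightarrow F \longrightarrow I_{Y \cup \pi(Z)}(A)
\end{equation}
whose last map is onto away from a curve.

Let $\OO(B) \subset F$ be an invertible subsheaf with $2B \cdot H^2 \geq K_X \cdot H^2$. It cannot lie in $\OO(K_X-A)$, since $2A-K_X$ is ample. Hence some divisor in $|A-B|$ contains $\pi(Z)$, contrary to proposition~\ref{config}(3). So $F$ is stable, and is an instanton.

The same proposition, with (\ref{down}) and $H^0(\omega_X)=0$, gives $H^0(F(A))=0$. Dually $H^3(F(-A))=0$. The symmetric square of the last map in (\ref{down}) gives a map
\[
S^2F(-K_X) \longrightarrow I_Y^2(2A-K_X)
\]
which away from a curve is onto with kernel $F(-A)$. Its source is a direct summand of $\mathcal{E}nd\,F$. By $(*)$ and theorem~\ref{curve} we conclude that $\ext^2(F,F) \geq r$.

A general $R$ avoids $Z$, so $G|_R$ is an extension of $\OO(-1)$ by $\OO(K \cdot R+1)$, and has no sections. The map $\pi^*F|_R \to G|_R$ is injective, so $H^0(\pi^*F|_R)=0$. All summands of $\pi^*(F \otimes F)|_R$ then have degree $\leq -2$. As these curves cover a dense subset of $X$, we get $\Ext^3(F,F)^\vee=H^0(F \otimes F)=0$.

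For the last assertion it suffices to show that the composite $\pi^*F \to G \to \OO(L)$ vanishes on no divisor. Off the exceptional locus it vanishes only on $Z$. Let $\Phi$ be a general fibre of an exceptional prime divisor. Then $G|_\Phi$ has degree $-1$, so it has a nonzero section. Near $\Phi$ the sheaf $I_\Phi G$ is a quotient of $G^{\oplus 3}$, so $R^1\pi_*(I_\Phi G)=0$ and the section lifts to a local section of $F$. Its image in $\OO_\Phi(L)$ is nonzero, because $K-L$ has negative degree on $\Phi$.
\end{proof}

\section{Singular instantons}

A nonzero obstruction space does not by itself give a singular point, since the bundle might lie on a smooth component of excess dimension. We will exclude this by comparing tangent spaces near a non-locally free sheaf. The sheaves in question are elementary transformations along a rational curve. They are used in \cite{Faenzi} and \cite{JMT} to raise the charge of an unobstructed instanton, and we need to know how they affect a nonzero obstruction space.

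\begin{proposition} \label{elementary}
Let $F$ be a rank two bundle on $X$ with determinant $\omega_X$. Let $R \subset X$ be a smooth rational curve with globally generated normal bundle $N$, such that $H^0(F|_R)=0$. Put $\theta=\OO_R(-1)$, and let $F_a$ be the kernel of a surjection $a : F \to \theta$. Then
\[
\ext^2(F_a,F_a)=\ext^2(F,F)-\operatorname{rk}\bigl(a \otimes a : H^1(X,F \otimes F) \to H^1(R,\theta^{\otimes 2}) \simeq \C\bigr).
\]
\end{proposition}

\begin{proof}
The bundle $F^\vee \otimes \theta$ on $R$ is globally generated, so $\Ext^i(F,\theta)=0$ for $i>0$. The isomorphisms $F \simeq F^\vee \otimes \omega_X$ and $\omega_X \otimes \det N \simeq \theta^{\otimes 2}$ give
\[
\mathcal{E}xt^2(\theta,F)=F \otimes \theta^\vee \otimes \det N \simeq F^\vee \otimes \theta .
\]
Also $\mathcal{E}xt^q(\theta,\theta)=\wedge^qN$. None of these sheaves has higher cohomology. Therefore $\Ext^3(\theta,F)=\Ext^3(\theta,\theta)=0$, and composition with $a$ is the map
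\[
a_* : \Ext^2(\theta,F)=H^0(F^\vee \otimes \theta) \longrightarrow H^0(\det N)=\Ext^2(\theta,\theta)
\]
induced by the Koszul sequence $0 \to \OO_R \xrightarrow{\,a\,} F^\vee \otimes \theta \to \det N \to 0$. It is onto, and its kernel is spanned by the element $b$ corresponding to the section $a$.

Applying $\Hom(-,F)$ and $\Hom(-,\theta)$ to $0 \to F_a \to F \to \theta \to 0$ gives an exact sequence
\[
\Ext^1(F_a,F) \longrightarrow \Ext^2(\theta,F) \xrightarrow{\,a^*\,} \Ext^2(F,F) \longrightarrow \Ext^2(F_a,F) \longrightarrow 0 ,
\]
as well as $\Ext^1(F_a,\theta) \simeq \Ext^2(\theta,\theta)$ and $\Ext^2(F_a,\theta)=0$. Under this isomorphism the image of $\Ext^1(F_a,F)$ in $\Ext^1(F_a,\theta)$ is $a_*(\ker a^*)$. Applying $\Hom(F_a,-)$ now gives
\[
0 \longrightarrow \Ext^2(\theta,F)/(\ker a^*+\C b) \longrightarrow \Ext^2(F_a,F_a) \longrightarrow \coker a^* \longrightarrow 0 .
\]
So $\ext^2(F_a,F_a)$ equals $\ext^2(F,F)$ if $a^*b=0$, and is one less otherwise.

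By Serre duality $a^*$ is the transpose of $1 \otimes a : H^1(X,F \otimes F) \to H^1(R,F \otimes \theta)$, and $b$ is the linear form $a \otimes 1$ on the second space. Thus $a^*b$ is, up to a nonzero scalar, the linear form $a \otimes a$.
\end{proof}

Among all admissible pairs choose $(Z,u)$ for which $\ext^2(F_{Z,u},F_{Z,u})$ is minimal. Write $F=F_{Z,u}$ and $e=\ext^2(F,F)$. By theorem~\ref{obstructed} we have $e \geq r \geq 1$.

\begin{theorem} \label{singular}
Let $R$ be a general member of any full family of $L$-degree $-1$, and let $u' \in U_{Z \sqcup R}$ be general. Then the instanton $F'=F_{Z \sqcup R,u'}$ is a singular point of the moduli scheme of stable sheaves. It satisfies $\ext^2(F',F')=e$ and $c_2(F')=c_2(F)+[\pi(R)]$.
\end{theorem}

\begin{proof}
We identify $R$ with its image in $X$. Its normal bundle in $X$ is ample, as it contains the normal bundle in $W$ as a subsheaf of full rank. By theorem~\ref{obstructed}, proposition~\ref{elementary} applies to $F$ and $R$, and the natural map $a_0 : F \to \OO_R(L)=\theta$ is onto. Push forward (\ref{kernel}). We see that $u$ is regular as an element of $U_{Z \sqcup R}$, and that
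\[
F_{Z \sqcup R,u}=F_{a_0}.
\]
So $F_{a_0}$ belongs to two flat families with irreducible base. The first consists of the sheaves $F_{Z \sqcup R,u'}$ with $u'$ regular. The second consists of the sheaves $F_a$ with $a$ surjective. This gives the formula for $c_2(F')$.

The sheaves $F_a$ have double dual $F$. Hence they are slope stable, and $\Ext^3(F_a,F_a)=0$ because $\Hom(F_a,F_a \otimes \omega_X) \subset \Hom(F,F \otimes \omega_X)=0$. The same holds for $F'$ by theorem~\ref{obstructed}. Put $\delta=1-\chi(F_{a_0},F_{a_0})$. At all these sheaves the tangent space of the moduli scheme has dimension $\delta+\ext^2$. By the minimality of $e$ and by proposition~\ref{elementary},
\begin{equation} \label{bounds}
\ext^2(F',F') \geq e, \qquad \ext^2(F_{a_0},F_{a_0}) \leq e .
\end{equation}

We claim that $\ext^2(F_a,F_a)=e-1$ for general $a$. Since $H^1(\omega_X)=0$, the dual of $\Ext^2(F,F)$ is $H^1(X,S^2F)=H^1(W,\pi^*S^2F)$. Fix a nonzero class $\xi$ in it before choosing $R$. All summands of $S^2F|_R$ have degree $\leq -2$, so $\xi|_R \neq 0$ by theorem~\ref{penrose}. The space dual to $H^1(R,S^2F)$ is $H^0(S^2(F^\vee \otimes \theta))$. It is spanned by squares of sections, because $F^\vee \otimes \theta$ is a globally generated bundle on $\PP^1$. Hence $(a \otimes a)(\xi) \neq 0$ for general $a$, and the claim follows from proposition~\ref{elementary}.

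Embed a neighbourhood $\mathcal{M}$ of $F_{a_0}$ in the moduli scheme as a closed subscheme of a smooth connected variety $P$ of dimension $\ext^1(F_{a_0},F_{a_0})$. This neighbourhood contains general members of both families. By (\ref{bounds}) we get $\dim P=\delta+e$, and the tangent space of $\mathcal{M}$ at $F'$ has this same dimension. By the claim, the tangent space at a general $F_a$ is smaller. So $\mathcal{M}$ is a proper closed subscheme of $P$, and
\[
\dim_{F'}\mathcal{M}<\delta+e=\dim T_{F'}\mathcal{M} . \qedhere
\]
\end{proof}

Both results of the introduction now follow by varying the family from which $R$ is taken.

\begin{proof}[Proof of theorems~\ref{main} and \ref{fano}]
By theorem~\ref{blowup}(3) there are a full family $V$ of $L$-degree $-1$ and a family of $L$-degree zero. Adding copies of the latter to $V$ gives full families of $L$-degree $-1$ on which $\pi^*H$ has arbitrarily large degree. Theorem~\ref{singular} then gives theorem~\ref{main}.

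Now let $X$ be Fano with Picard group $\Z H$. Then $X$ is rationally connected \cite[V.2]{Kollar} and contains a rational curve of $H$-degree one \cite{IP}. Lift it to a rational curve $\ell \subset W$, and let $\Phi$ be the fibre over a general point of $Y$. The class $\gamma=[\ell]-(L \cdot \ell)[\Phi]$ satisfies $\pi^*H \cdot \gamma=1$ and $L \cdot \gamma=0$. By (c) and (d) it is the difference of the classes of two families $V_1$ and $V_2$. After adding the same family to both we may assume that $L \cdot V_1=L \cdot V_2=0$.

The degrees of $\pi^*H$ on $V_1$ and $V_2$ are consecutive positive integers. So every large integer is the degree of $\pi^*H$ on a full family of $L$-degree $-1$, obtained by adding copies of $V_1$ and $V_2$ to $V$. By theorem~\ref{singular} every large integer is the charge of a singular point with $\ext^2 \geq r$.
\end{proof}

\end{document}
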